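# On Lipschitz differentiation in $L^p$ for every $p>1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a Lipschitz map $\mathbf W_0:\mathbb R^n\to\mathbf G(n,n-1)$, we prove that the local maximal operator along the hyperplanes $x+\mathbf W_0(x)$ is bounded on $L^p$ for every $p>1$. Hence Zygmund's differentiation conjecture holds in the whole range $p>1$, in the plane and in codimension one in any dimension. This range is optimal.

## 1. Foreword

Attach to each $x\in\mathbb R^n$ an affine plane $\mathbf W(x)=x+\mathbf W_0(x)$. Can a function be recovered at $x$ from its values on $\mathbf W(x)$ near $x$? Nikodým's set shows that continuity of $\mathbf W_0$ does not suffice. For Lipschitz $\mathbf W_0$, Th. De Pauw proved that these planes detect null sets [5]. He later proved that a Borel set has upper density at least $2^{-n}$ along $\mathbf W(x)$ at almost each of its points [6]. Behind these results stands a conjecture of A. Zygmund: the averages of $f\in L^2(\mathbb R^2)$ along a Lipschitz field of lines converge to $f$ almost everywhere.

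J. Bourgain [1] treated analytic fields; see [17] for recent work on the conjecture. M. Lacey and X. Li [13] bounded from $L^2$ to weak $L^2$ a maximal operator over the rectangles whose direction is popular for the field. F. Di Plinio and I. Parissis [8] obtained differentiation along measurable planar fields for functions of positive Sobolev regularity. The singular integral analogue, conjectured by E. M. Stein, was recently established in $L^2(\mathbb R^2)$ by OpenAI [15]. None of these works gives the maximal inequality for Lipschitz fields. We obtain it at every exponent for which it can hold.

**Theorem.** *Let $n\ge2$ and let $\mathbf W_0:\mathbb R^n\to\mathbf G(n,n-1)$ be Lipschitz. Denote by $A_rf(x)$ the $\mathscr H^{n-1}$ mean of $f$ on $\mathbf B(x,r)\cap\mathbf W(x)$.*

*(A) For every $1<p\le\infty$,*
$$\Big\|\sup_{0<r\le c(n)/\operatorname{Lip}\mathbf W_0}A_r|f|\Big\|_p\le C(n,p)\|f\|_p .$$

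*(B) If $f\in L^p_{\rm loc}(\mathbb R^n)$ for some $p>1$, then $A_r\big(|f-f(x)|\big)(x)\to0$ as $r\to0$, for almost every $x$.*

*(C) Conclusion (B) fails for $p=1$ and some $C^\infty$ field of lines in the plane.*

In particular, in codimension one the density considered in [6] exists and equals $1$. We say nothing about higher codimension.

We now describe the proof. A covering argument (Section 3) shows that the infimum $p_*$ of the admissible exponents is at most $2$. The main task is to show that $p_*=1$. Suppose not, and let $E$ be nearly extremal at the exponent $p_*$, with density $\alpha$ on a family of pieces of hyperplanes.

At a typical point of such a piece, the martingale of $\mathbf 1_E$ falls from $\alpha$ to $0$. Its square function is therefore at least $c\alpha$ in quadratic mean. We show that it is in fact at most $\alpha^{1+c}$. In the space of hyperplanes, the typical pieces lie near few Lipschitz graphs (Section 5). This lets us treat one vertical frequency at a time (Section 6).

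At one frequency, either an average has cancellation, or the phase of the function nearly determines the slope of the hyperplane. In the second case the slopes through a point form a tree with few branchings. The Lipschitz condition bounds the weight of such a tree by $\alpha^{-\gamma}$, with $\gamma$ arbitrarily small (Sections 4 and 7). Extremality would require a weight $\alpha^{1-p_*}$.

Several ideas are borrowed. Popularity comes from [13], and selection by a vertical maximal function from [3], [16], [13]. Graphs are built from stopping distances as in [4], and from counts of points in cones as in [2]. Jones' numbers were brought to this subject in [11], [7]. Iterating a small loss of phase coherence through many scales is D. Dolgopyat's method [9]. The closest precedent for Section 4 is [15], where a phase gain is iterated along a tree of directions and combined with a count of popular directions. We use no result of [15].

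## 2. Preliminaries

**2.1 (Notation).** Put $m=n-1$ and write $x=(\sigma,y)\in\mathbb R^m\times\mathbb R$. Lebesgue measure is $|\cdot|$, and $\langle g\rangle_J$ is the mean of $g$ on $J$. A cube $J\subset\mathbb R^m$ has side $l(J)$ and concentric dilates $cJ$. A *dyadic number* is a power of $2$. The Hardy–Littlewood operators in $\mathbb R^m$ and in the variable $y$ are $\mathsf M$ and $\mathsf M_y$.

Fix $3^m$ dyadic grids such that each cube lies in a cube of one of them at most $6$ times as large. Let $I^*$ be such a cube for $30I$.

Constants $c,C$ depend only on $m$. Constants implicit in $\lesssim$ may also depend on fixed exponents and on the parameters $\gamma,\Lambda,\eta,\zeta$ below. Infima over Borel families are universally measurable, and choices are made measurably by von Neumann's selection theorem.

**2.2 (Slope fields).** Let $u:\mathbb R^n\to\mathbb R^m$ be continuous, with $|u|\le1$ and $|u(\sigma,y)-u(\sigma,y')|\le|y-y'|$. Define
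$$\ell_x(t)=y+u(x)\cdot(t-\sigma),\qquad \mathcal Mf(x)=\sup_{r\le1/2}\big\langle|f(\cdot,\ell_x)|\big\rangle_{\mathbf B(\sigma,r)} .$$
For $|t-\sigma|\le\frac12$, the map $y\mapsto\ell_{(\sigma,y)}(t)$ is a bijection with difference quotients in $[\frac12,\frac32]$. So for $z=(t,y')$ there is a unique point $x(\sigma,z)$ above $\sigma$ whose hyperplane contains $z$. Also, each single average is bounded on every $L^p$, so we may restrict the supremum to small $r$ whenever convenient.

Let $p_*$ be the infimum of those $p>1$ for which $\mathcal M$ is bounded on $L^p$ uniformly in $u$.

**2.3 (Popularity).** For an affine function $\ell$ and a cube $I$ put
$$\Delta_\ell(\sigma)=u(\sigma,\ell(\sigma))-\nabla\ell,\qquad P(\ell,I,\theta)=|I|^{-1}\big|I\cap\{|\Delta_\ell|\le\theta\}\big| .$$
We write $\Delta_x=\Delta_{\ell_x}$, and note that $\Delta_{(\sigma,y)}(\sigma)=0$. For $\sigma,t\in I$ the Lipschitz condition gives
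$$|\Delta_\ell(\sigma)-\Delta_{\ell'}(\sigma)-(\nabla\ell'-\nabla\ell)|\le|\ell(t)-\ell'(t)|+|\nabla\ell-\nabla\ell'|\operatorname{diam}I.\tag{1}$$

**2.4 (Systems).** A *system* is a bounded Borel set $F$ with a Borel map $x\mapsto I(x)\ni\sigma$. This map takes finitely many values, in one dyadic grid $\mathscr D$, all of diameter at most $10^{-3}$. Put $P_x(\theta)=P(\ell_x,I(x),\theta)$ and
$$d\mu_t(x)=\mathbf 1_F(x)\frac{\mathbf 1_{I(x)}(t)}{|I(x)|}\,dx,\qquad d\mu=d\mu_t\,dt .$$
For $S\subset F$ and $z=(t,y)$ put
$$\rho_S(z)=\int\mathbf 1_S(x)\frac{\mathbf 1_{I(x)}(t)}{|I(x)|}\bigg|_{x=x(\sigma,z)}d\sigma,\qquad\rho=\rho_F .$$
The image of $\mu_t|_S$ under $x\mapsto\ell_x(t)$ has density comparable to $\rho_S(t,\cdot)$.

**2.5 (One frequency).** Let $\mathbb H$ be the Hilbert space of real functions on $\mathbb R$ with spectrum in $\{\frac14\le|\xi|\le1\}$ and finite norm $\|g\|^2=\int g(h)^2(1+|h|)^{-4}dh$. The translation $\tau_h$, and its derivatives in $h$, have norm $\lesssim(1+|h|)^2$. Hence the norm of a Fourier multiplier is controlled by the $C^4$ norm of its symbol on $\{\frac18\le|\xi|\le2\}$. The symbol $h/(e^{ih\xi}-\lambda)$ gives
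$$\|\tau_hg-\lambda g\|\ge c|h|\,\|g\|\qquad(|h|\le1,\ \lambda\in\mathbb R).\tag{2}$$

For real $f\in L^2\cap L^\infty$, let $f=\sum_\delta f_\delta$, $\delta$ dyadic, be a Littlewood–Paley decomposition in $y$, with $f_\delta$ having frequencies $\frac14\le|\delta\xi|\le1$. Put
$$\mathbf f_\ell(t)=f_\delta(t,\ell(t)+\delta\,\cdot)\in\mathbb H,\qquad f_\delta^*(t,y)=\|f_\delta(t,y+\delta\,\cdot)\|\lesssim\mathsf M_yf_\delta(t,y).$$
Then $\mathbf f_{\ell'}=A\mathbf f_\ell$, where $A(t)=\tau_{(\ell'-\ell)(t)/\delta}$.

We compare averages by summation by parts. Let $T_i\to T$ be random points adapted to a filtration $(\mathscr F_i)$, and let $g_i=\mathbb E[\mathbf f(T)|\mathscr F_i]$. For an operator valued Lipschitz function $A$,
$$\mathbb E[A(T)\mathbf f(T)|\mathscr F_i]=A(T_i)g_i+\sum_{k\ge i}\mathbb E\big[(A(T_{k+1})-A(T_k))g_{k+1}\big|\mathscr F_i\big].\tag{3}$$

**2.6 (Two quoted theorems).** Beyond standard harmonic analysis we use the following.

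(a) *(Mendel–Naor [14, Theorem 1.1].)* For $0<\gamma<1$, a metric space with $N$ points has a subset of at least $N^{1-\gamma}$ points which is equivalent to an ultrametric space with distortion at most $128/\gamma$.

(b) *(Dorronsoro [10], Jones [12].)* Let $A:\mathbb R\to\mathbb R^m$ be $C$-Lipschitz. For each dyadic interval $Y$ there are an affine $A_Y$ with $|A_Y'|\lesssim1$ and a number $\beta_Y\lesssim1$ such that
$$|A-A_Y|\le\beta_Y|Y|\big(1+\operatorname{dist}(\cdot,Y)/|Y|\big)^2,\qquad\sum_{Y\subset Y_0}\beta_Y^2|Y|\lesssim|Y_0| .$$
The usual statement concerns the error on $3Y$. This version follows by adding the numbers of the $j$th ancestors of $Y$ with weights $2^{-j}$.

## 3. Upper bound for crossings

**3.1. Proposition.** *Let $0<\gamma<1$. Each system $F$ has a subsystem $F'$, with $|F'|\ge|F|/2$, which has the following property. If $\ell$ is affine, $I\in\mathscr D$, $\operatorname{diam}I\le10^{-3}$ and $\bar\theta\ge0$, then*
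$$\langle\rho_S(\cdot,\ell)\rangle_I\lesssim P(\ell,I,4\bar\theta)^{1-\gamma},\qquad S=\{x\in F':I(x)\subset I,\ |u(x)-\nabla\ell|\le\bar\theta\}.$$

*Proof.* Let $\gamma'=\gamma/3$. The numbers $\theta$, $\varepsilon\le1$, $\nu\le1$ and $N\ge1$ are dyadic, and $B$ is a large constant.

*First selection.* Let $\Psi_\nu(z)=\rho_{\{x:\,P_x(|u(z)-u(x)|)\le\nu\}}(z)$. The set of $t\in I(x)$ with $P_x(|\Delta_x(t)|)\le\nu$ has density at most $\nu$, so $\int\Psi_\nu\lesssim\nu|F|$. For every $\nu$, remove from $F$ the set $\{\mathsf M_y\Psi_\nu>B\nu^{1-\gamma'}\}$. This removes at most $|F|/4$.

*Second selection.* Call $\theta$ *$\varepsilon$-critical* for $x$ if there is a cube $I'\supset I(x)$ in $\mathscr D$ such that $P(\ell_x,I',4\theta)\ge\varepsilon$, while $P(\ell_x,I'',\theta/8)<\varepsilon/2$ for all dyadic $I''$ with $I(x)\subset I''\subset I'$. Such a $\theta$ is less than $16$. Let $S_{\varepsilon,N,\theta}$ be the set of $x$ for which $\theta$ is among the $N$ largest $\varepsilon$-critical numbers. Thus $\sum_\theta|S_{\varepsilon,N,\theta}|\le N|F|$.

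For $S\subset F$ and $j=1,2$ put
$$K^j_S(\sigma,y')=\int\mathbf 1_S(x)\,\frac{\mathbf 1\{|y-y'|\le j\theta\operatorname{diam}I(x)\}}{\theta\operatorname{diam}I(x)}\,dy,\qquad x=(\sigma,y).$$
By duality with $\mathsf M_y$ we have $\|K^2_S\|_b^b\lesssim|S|$ for $b=2/\gamma'$. From each $S=S_{\varepsilon,N,\theta}$ remove the points where $K_S^2>B(N/\varepsilon)^{\gamma'}$. In total this removes at most $|F|/4$. What is left of $F$ is $F'$, and
$$K^1_{S_{\varepsilon,N,\theta}\cap F'}\le B(N/\varepsilon)^{\gamma'}\quad\text{everywhere}.\tag{4}$$
Indeed, among the points contributing to the left side, take one with the smallest cube. All the others contribute to $K^2_S$ at that point.

*Reduction.* Only those $x\in S$ for which $\ell_x=\ell$ somewhere in $I(x)$ matter. Those with $u(x)=\nabla\ell$ contribute at most $P(\ell,I,0)$. Let $S_\theta$ consist of those with $\theta/2<|u(x)-\nabla\ell|\le\theta$. By (1), their coordinate $\sigma$ lies in
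$$G_\theta=I\cap\{\theta/4\le|\Delta_\ell|\le2\theta\}.$$
Fix $\varepsilon$ and consider the $\theta$ with $\varepsilon\le P(\ell,I,2\theta)<2\varepsilon$. For these, $\sum|G_\theta|\lesssim\varepsilon|I|$. It suffices to bound their contribution to $\int_I\rho_S(t,\ell(t))dt$ by $\lesssim\varepsilon^{1-\gamma}|I|$.

Fix $\sigma\in G_\theta$ and let $x_t=(\sigma,y_t)=x(\sigma,(t,\ell(t)))$. If $t'-t$ is parallel to $\Delta_\ell(\sigma)$, then (1) gives
$$\tfrac32|y_t-y_{t'}|\ge|(u(x_t)-\nabla\ell)\cdot(t'-t)|\ge c\theta|t-t'| .$$
Hence, for cubes $J\subset I$ and sets $Y\subset\mathbb R$,
$$|\{t\in J:y_t\in Y\}|\lesssim l(J)^{m-1}|Y|/\theta.\tag{5}$$

*Case A: those $x\in S_\theta$ with $P(\ell_x,I'',\theta/8)\ge\varepsilon/2$ for some dyadic $I''$, $I(x)\subset I''\subset I$.* Sort them by the least dyadic $\nu\ge\max\{\varepsilon,P_x(\theta/8)\}$. Split them further into boundedly many classes whose slopes have diameter at most $\theta/20$. By (1), $I(x)$ lies in a maximal dyadic cube $Q\subset I$ in which $G_\theta$ has density at least $\nu/2$. These cubes have total measure at most $2|G_\theta|/\nu$.

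Fix a class and $Q$. Partition $Q$ into the maximal dyadic cubes $J$ which strictly contain no cube $I(x)$ of the class. Consider the $x$ for which $\ell_x=\ell$ somewhere in $J\cap I(x)$. They form two groups, according as $I(x)=J$ or $I(x)\supsetneq J$. For the first group let $x'=(\sigma',y')$ be any member. For the second let $x'$ be a point of the class whose cube lies in the parent of $J$.

Each $x$ in the group satisfies $\sigma'\in I(x)$ and $|\ell_x(\sigma')-y'|\le4\theta\operatorname{diam}J$. Therefore $|u(\sigma',\ell_x(\sigma'))-u(x)|\le\theta/8$, and $x$ is counted by $\Psi_\nu$. Since $x'$ survived the first selection, the group has $\mu_{\sigma'}$ measure $\lesssim\nu^{1-\gamma'}\theta\,l(J)$. By (5) it contributes $\lesssim\nu^{1-\gamma'}|J|$ to the integral over $J$. Summing over $J$, $Q$, $\nu\ge\varepsilon$ and $\theta$ gives $\lesssim\varepsilon^{1-\gamma'}|I|$.

*Case B: the other $x\in S_\theta$.* By (1), $P(\ell_x,I,4\theta)\ge\varepsilon$, so $\theta$ is $\varepsilon$-critical for $x$. Suppose $\theta'\ge64\theta$ is also critical, with cube $I'$. Since $P(\ell_x,I,\theta'/8)\ge\varepsilon$, we must have $I'\subset I$. The shell $\{\theta'/16\le|\Delta_\ell|\le8\theta'\}$ then has density at least $\varepsilon/2$ in $I'\ni\sigma$.

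Let $N(\sigma)$ be $6$ plus the number of these shells having density at least $\varepsilon/2$ in some dyadic subcube of $I$ containing $\sigma$, rounded up to a dyadic number. Then $x\in S_{\varepsilon,N(\sigma),\theta}$. The weak $(1,1)$ inequality gives $\int_IN\lesssim|I|/\varepsilon$. By (4), (5) and Hölder's inequality, the contribution is
$$\lesssim\sum_\theta\int_{G_\theta}(N/\varepsilon)^{\gamma'}\lesssim\varepsilon^{1-3\gamma'}|I|.\qquad\square$$

**3.2. Corollary.** *One has $\int\rho_{F'}^2\lesssim|F|$. Hence $\mathcal M$ is of weak type $(2,2)$, and $p_*\le2$.*

*Proof.* Expand the square, order each pair by the size of its cubes, and apply 3.1 with $\ell=\ell_x$, $I=I(x)$, $\bar\theta=2$. If $\langle|f|(\cdot,\ell_x)\rangle_{I(x)}\ge\lambda$ on $F$, then $\lambda|F'|\lesssim\int|f|\rho_{F'}\lesssim\|f\|_2|F|^{1/2}$. $\square$

## 4. Trees of slopes

**4.1 (Parameters and trees).** Let $0<\gamma<\frac1{10}$. Choose $\Lambda$ large in terms of $\gamma$. Put $L=e^{2C_1\Lambda}$, where $C_1=C_1(m)$ is fixed in 4.4. Then choose $\eta\le L^{-10}$ small, and put $s=1+\eta$. Finally let $\alpha>0$ be small and $a=\log(1/\alpha)$.

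A *tree* is a finite set $\mathscr T\subset\mathbb R^m$ with an ultrametric $\mathsf d$ whose nonzero values are powers of $L$, and such that
$$\frac{\gamma}{128L}\,\mathsf d(v,v')\le|v-v'|\le\mathsf d(v,v').$$
Its *nodes* are the $\mathsf d$-balls $\omega$ with at least two points. We write $\theta_\omega=L^j$ for the $\mathsf d$-diameter of $\omega$ and call $j$ its *level*. The *children* of $\omega$ are its maximal proper subballs. There are at most $L^{3m}$ of them. The *depth* is the largest number of nodes containing one point.

Subsets of trees are trees. By 2.6(a), any set of $N$ slopes contains a tree with at least $N^{1-\gamma}$ points.

**4.2. Proposition.** *Let $k_0\ge1$ be an integer. To each affine $\ell$ and each cube $I$ of diameter at most $1/L$ one can attach a set $X(\ell,I)\subset I$, of measure at most $2^{-k_0}|I|$, so that the following holds.*

*Let $z=(t,y)$, $\varepsilon\ge4^{-k_0}$, and let $\mathscr T$ be a tree of depth at most $g$. Assume that each $v\in\mathscr T$ has an **$\varepsilon$-certificate**, that is, a triple $(\ell_v,I_v,\theta_v)$ such that*

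1. *$t\in I_v\setminus X(\ell_v,I_v)$ and $P(\ell_v,I_v,\theta_v)\ge\varepsilon$;*
2. *$|\ell_v(t)-y|\le\theta_v$ and $|\nabla\ell_v-v|\le\theta_v$;*
3. *$L\theta_v\le|v-v'|$ for all other $v'\in\mathscr T$.*

*If the $I_v$ belong to one dyadic grid, then $\varepsilon\,\#\mathscr T\le e^{2\gamma k_0}(B_0\log L)^g$, where $B_0=B_0(m,\gamma)$.*

*Proof. The exceptional set.* Let $b\in[4^{-k_0},1]$ be dyadic. A pair $I'\supset I''$ of dyadic subcubes of $I$ is a *$b$-step* if, for some power $\theta$ of $L$,
$$\max_{I''\subset Q\subset I}P(\ell,Q,5\theta)\le b,\qquad\sum_\kappa\ \max_{I''\subset Q\subset I'}\langle\mathbf 1_{\{\Delta_\ell\in\kappa\}}\rangle_Q\ge C_2\,b\log L .$$
Here $Q$ is dyadic, and $\kappa$ runs over the lattice cubes of side $\theta/L$ contained in $\mathbf B(0,5\theta)$.

We claim that, given $I'$ and $b$, the cubes $I''$ cover at most $|I'|/8$ if $C_2$ is large. In the sum, the $\kappa$ meeting $\mathbf B(0,\theta/L)$ and the terms below $b(10L)^{-m}$ contribute at most $Cb$. Put $G_\kappa=I'\cap\{\Delta_\ell\in\kappa\}$. On $I''$, each other term is at most
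$$\min\{b,\mathsf M\mathbf 1_{G_\kappa}\}\,\mathbf 1\{\mathsf M\mathbf 1_{G_\kappa}\ge b(10L)^{-m}\}.$$
This function has integral at most $C|G_\kappa|\log L$. Summed over the remaining $\kappa$ and over all $\theta$ with $P(\ell,I',5\theta)\le b$, the measures $|G_\kappa|$ total at most $Cb|I'|$. Chebyshev's inequality proves the claim.

Let $X(\ell,I)$ be the union of the last cubes of all chains of $2k_0$ consecutive steps starting at $I$, with nondecreasing values of $b$. A step remains a step when $I'$ is enlarged, so the claim can be iterated on maximal cubes. There are at most $2^{4k_0}$ sequences of values of $b$. Hence $|X|\le2^{4k_0}8^{-2k_0}|I|$.

*The count.* Pick $v_\omega\in\omega$ for each node or singleton $\omega$, with $\theta_{\{v\}}=\theta_v$. Put
$$G_\omega=\{\sigma:|u(x(\sigma,z))-v_\omega|\le10\theta_\omega\}.$$
The sets $G_{\omega'}$ of the children of $\omega$ lie in $G_\omega$, and their overlap is at most $C\gamma^{-m}$. For $v\in\omega$, (1) gives two facts on $I_v$:

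- $\{|\Delta_{\ell_v}|\le5\theta_\omega\}\subset G_\omega$.
- Each $G_{\omega'}$ is covered by $C$ of the sets $\{\Delta_{\ell_v}\in\kappa\}$ with $\theta=\theta_\omega$, and each $\kappa$ is used by at most $C\gamma^{-m}$ children.

Let $\mathscr C$ be a finite string of consecutive dyadic cubes containing $t$, and put $b(\omega,\mathscr C)=\max_{Q\in\mathscr C}\langle\mathbf 1_{G_\omega}\rangle_Q$. Let $B_1=B_1(m,\gamma)$ be large. For a node $\omega$, cut $\mathscr C$, from its smallest cube upwards, into minimal strings $\mathscr C_0,\mathscr C_1,\dots$ satisfying
$$\sum_{\omega'\text{ child of }\omega}b(\omega',\mathscr C_i)\ge B_1\,b(\omega,\mathscr C)\log L .$$
The last string may fall short. By the bound on the overlap, the sum never exceeds twice the right side.

Start with the root and a string containing all the $I_v$, and repeat with each pair $(\omega',\mathscr C_i)$. For $v\in\mathscr T$, let $N_v$ be the sum, over the nodes containing $v$, of the index $i$ of the string containing $I_v$. Induction on the depth gives
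$$\sum_{v\in\omega,\ I_v\in\mathscr C}\varepsilon e^{-\gamma N_v}\le\Big(\frac{2B_1\log L}{1-e^{-\gamma}}\Big)^{\operatorname{depth}\omega}b(\omega,\mathscr C).$$

It remains to check that $N_v<2k_0$. The number $N_v$ counts disjoint complete strings of subcubes of $I_v$. List them by decreasing size. By the two facts above, $I_v$ followed by their smallest cubes is a chain of $N_v$ steps. The value of $b$ for a step is $b(\omega,\mathscr C)$ rounded up to a dyadic number. These values are nondecreasing, since later strings come from nodes at least as close to the root. As $t\notin X(\ell_v,I_v)$, we are done. $\square$

**4.3 (Definition of coherence).** Fix $f$ and $\delta$ as in 2.5. Let $U_k$, $k\in\mathbb Z$, be independent, with one smooth density supported in $\mathbf B(0,\frac12)$. Given $\ell$, $t$ and $j$, put
$$T_i=t+\delta\sum_{j\le k<j+i}L^{-k}U_k,\qquad g_i=\mathbb E[\mathbf f_\ell(T_\infty)\mid T_0,\dots,T_i].$$
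Define
$$\mathbf f_{\ell,j}(t)=g_0,\qquad\mathscr E_j(t)=\sum_{i\ge0}2^{-i-1}\mathbb E\|g_i\|^s,\qquad d_j^\ell(t)=1-\frac{\|g_0\|^s}{\mathscr E_j(t)}\in[0,1].$$
If $\mathscr E_j(t)=0$ we set $d^\ell_j(t)=1$.

For a given realization of $(U_k)$, put $t_j=t-\delta\sum_{k\ge j}L^{-k}U_k$. We say that $\ell$ is *coherent at $t$ from level $j_0$* if $\sum_{j\ge j_0}d_j^\ell(t_j)\le4\eta a$.

The definitions give $\mathbb E\,\mathscr E_{j+1}(T_1)=(1+d^\ell_j(t))\mathscr E_j(t)$. Iterating, and using Jensen's inequality,
$$\|\mathbf f_{\ell,j}(t)\|^s\le\mathscr E_j(t)\le\mathbb E\Big[\|\mathbf f_\ell(T_\infty)\|^s\prod_{i\ge0}\big(1+d^\ell_{j+i}(T_i)\big)^{-1}\Big].$$
Integrate in $t$, take $T_\infty$ as the new variable, and use $1+d\ge e^{d/2}$. If $\delta L^{-j}\le l(J)/2$, we get
$$\int_J\|\mathbf f_{\ell,j}\|^s\le\mathbb E\int_{2J}\big(\alpha^{2\eta}+\mathbf 1\{\ell\text{ is coherent at }t\text{ from level }j\}\big)\|\mathbf f_\ell(t)\|^s\,dt.\tag{6}$$

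**4.4.** *Let $K=L^{-j}|\nabla\ell-\nabla\ell'|$ and assume $|\ell(t)-\ell'(t)|\le(1+K)\delta$. Write $d=d_j^\ell(t)$ and $d'=d_j^{\ell'}(t)$.*

1. *If $1/L<K\le1$ and $d\le\Lambda\eta$, then $d'\ge L^{-4}$.*
2. *If $K\ge L$ and $d'\le\frac12$, then $d\ge\eta K^{-13}$.*

*Proof.* In this proof implicit constants depend only on $m$, and primes refer to $\ell'$. We may assume $d,d'\le\frac12$ and $\mathscr E_j(t)=1$. Then
$$\mathbb E\|g_i\|\le2^{i+1},\qquad\mathbb E\|g_i\|^s-\|g_0\|^s\le2^{i+1}d .$$
By (3), the number $\mathscr E'_j(t)^{1/s}$ and its inverse are $\lesssim(1+K)^3$.

(1) Let $e,e'$ be the unit vectors along $g_0,g_0'$. Since $\mathbb E[\|g_1\|-(g_1,e)]\lesssim d$, Cauchy–Schwarz gives $\mathbb E\big\|g_1-\|g_1\|e\big\|\lesssim\sqrt d$. Likewise $\mathbb E\operatorname{dist}(g_1',\mathbb Re')\lesssim\sqrt{d'}$. With $h=(\ell'-\ell)(T_1)/\delta$, formula (3) gives $\mathbb E\|g_1'-\tau_hg_1\|\lesssim K/L$. Setting $W=\|g_1\|/\mathbb E\|g_1\|$, we obtain
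$$\mathbb E\big[W\operatorname{dist}(\tau_he,\mathbb Re')\big]\lesssim\sqrt d+\sqrt{d'}+K/L .$$

The variable $h$ ranges in an interval of length $K$ and has density $\lesssim1/K$. By (2), the values of $h$ for which this distance is below $cKL^{-1/2}$ form a set of diameter at most $KL^{-1/2}$. So the corresponding event $\Omega$ has probability $\lesssim L^{-1/2}=e^{-C_1\Lambda}$.

On the other hand, $\eta\,\mathbb E[W\log W]\le\mathbb EW^s-1\lesssim\Lambda\eta$. The entropy inequality gives
$$\mathbb E[W\mathbf 1_\Omega]\le\frac{\mathbb E[W\log W]+\log2}{\log(1/\mathbb P(\Omega))}\le\frac12$$
for a suitable $C_1(m)$. Thus $KL^{-1/2}\lesssim\sqrt{\Lambda\eta}+\sqrt{d'}+K/L$, and (1) follows.

(2) The Hessian of $\|\cdot\|^s$ is at least $\eta\|\cdot\|^{s-2}$. Hence
$$\eta\,\mathbb E\big[\|g_i-g_0\|^2(\|g_i\|+\|g_0\|)^{s-2}\big]\lesssim2^id .$$
Cauchy–Schwarz then gives $\mathbb E\|g_i-g_0\|\lesssim2^i\sqrt{d/\eta}$. Apply (3) to $\mathbf f_\ell-g_0$, with $A=\tau_{(\ell'-\ell)/\delta}$:
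$$\|g_0'-\mathbb E[A(T_\infty)]g_0\|\lesssim K^3\sqrt{d/\eta}.$$
The operator $\mathbb E[A(T_\infty)]$ is a multiplier. One factor of its symbol is the characteristic function of $U_j$ at a vector of length $K|\xi|$, which decays rapidly with all its derivatives. So its norm is $\lesssim K^{-4}$. Since $\|g_0'\|\gtrsim K^{-3}$, (2) follows. $\square$

**4.5. Proposition.** *Let $\mathscr T$ be a finite set of slopes. Assume that each $v\in\mathscr T$ is the slope of an affine function which is coherent at $t$ from a level $j_v$. Assume that these functions differ at $t$ by at most $\delta$, and that $|v-v'|\ge\alpha^{-\gamma}L^{j_v+3}$ whenever $v'\ne v$. If $\mathscr T$ is a tree, then it is a union of at most $\alpha^{-\gamma}$ trees of depth at most $13a/\Lambda$.*

*Proof.* Write $d_j(v)$ for the numbers $d_j^\ell(t_j)$ of the function with slope $v$. Points separated at a node of level $j$ are at a distance in $[L^{j-2},L^j]$.

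Call $v$ *calm* at a node of level $j$ if $d_{j-2}(v),d_{j-1}(v),d_j(v)\le\Lambda\eta$. Call the node calm if it has a calm point. By 4.4(1), every point outside the child containing a given calm point has one of these three numbers at least $L^{-4}$. We say that such points *turn* at this node. In particular all calm points lie in one child. Each $v$ turns at most $12L^4\eta a$ times, and lies in at most $12a/\Lambda$ nodes which are not calm.

If $v$ turns at level $j$, let $\lambda\ge3$ be least such that $d_{j-\lambda}(v)\le\frac12$. We then call the node *$\lambda$-marked*. Fewer than $8\eta a$ levels have $d_j(v)>\frac12$, and $8\eta\log L\le\gamma$. So the separation hypothesis gives $j-\lambda\ge j_v$.

Follow $v$ down from the root, and *record* its first turn, with data $(j_1,\lambda_1)$. Given $(j_i,\lambda_i)$, record the first turn at a level below $j_i-\lambda_i$. The windows $[j_i-\lambda_i,j_i]$ are disjoint, so
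$$\sum(\lambda_i+1)\le G:=56L^4\eta a .$$
Suppose the $i$th recorded turn occurs at the $n_i$th $\lambda_i$-marked node below the previous window. The sequence $(\lambda_i,n_i)_i$ is the *code* of $v$.

At each of the $n_i-1$ earlier marked nodes, $v$ does not turn, so it separates from the point which marks the node. If that node has level $j$, then 4.4(2) gives $d_{j-\lambda_i}(v)\ge\eta L^{-13\lambda_i}$. These levels $j-\lambda_i$ lie strictly between $j_i-\lambda_i$ and $j_{i-1}-\lambda_{i-1}$, so they are all distinct. Hence
$$\sum_i(n_i-1)L^{-13\lambda_i}\le4a .$$
To count codes, choose the $\lambda_i$, then the integer parts of these summands, then the $n_i$. This gives at most $\big(4eL^{13}(1+4a/G)\big)^G$ codes. That is at most $e^{\gamma a}$ when $\eta$ is small.

Suppose two points with the same code separate at a node $\omega$. By induction they have the same recorded turns down to and including $\omega$. If $\omega$ is calm, one of them turns there, so the level of $\omega$ lies in a window of both. Thus the points with a given code form a tree of depth at most $12a/\Lambda+G\le13a/\Lambda$. $\square$

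**4.6. Corollary.** *There is $C_0=C_0(m)\ge9$ with the following property. Put $k_0=\lceil C_0a\rceil$, and let $\mathscr T$ be as in 4.5, not necessarily a tree. Then $\#\mathscr T\le2^{k_0}$. If moreover each point has an $\varepsilon$-certificate at a point $(t,y)$, with $\varepsilon\ge4^{-k_0}$ and cubes in the grids of 2.1, then $\#\mathscr T\lesssim\alpha^{-C\gamma}/\varepsilon$.*

*Proof.* By 4.1 and 4.5, $(\#\mathscr T)^{1-\gamma}\le\alpha^{-\gamma}L^{39ma/\Lambda}=\alpha^{-\gamma-78mC_1}$. This gives the first claim. It also shows that passing to a tree of depth at most $13a/\Lambda$, with cubes in one grid, costs only a factor $\lesssim\alpha^{-C\gamma}$. Now apply 4.2, with $\Lambda$ so large that $(2B_0C_1\Lambda)^{13/\Lambda}\le e^\gamma$. $\square$

## 5. Common setting

**5.1 (Setting for Sections 5 to 7).** We assume $p_*>1$. Choose $\gamma$ small in terms of $p_*-1$, and then $\Lambda,L,\eta$ as in Section 4. Choose next $\zeta\ll\eta$, then $r_0\ll1/L$, and let $\alpha$ be sufficiently small. The sets $X(\ell,I)$ are formed with the $k_0$ of 4.6, so they have density at most $\alpha^6$. We assume the following.

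1. $E$ is bounded and Borel, and $f=\mathbf 1_E$.
2. $F$ is a system of positive measure with cubes of diameter at most $r_0$. It satisfies the conclusion of 3.1 with $\gamma/3$ in place of $\gamma$.
3. Each $I(x)$ contains a ball $Q(x)$ of comparable size, at distance at least $l(I(x))/24$ from its boundary, such that $\langle f(\cdot,\ell_x)\rangle_{Q(x)}\ge\alpha$.
4. $|E|\le\alpha^{p_*-\zeta}|F|$.

Put $w_\delta=\big(\sum_{\delta'\ge\delta}f_{\delta'}^{*2}\big)^{1/2}$ and $w=\sup_\delta w_\delta$. The Littlewood–Paley and Fefferman–Stein inequalities give $\int w^b\lesssim|E|$ for $1<b<\infty$. Let $g=f+w^{1/p_*}+w^2$ and $p=p_*+\zeta$. Then $\|g\|_p^p\lesssim|E|$, and $\mathcal M$ is bounded on $L^p$. Therefore
$$\int g(t,\ell_x(t))\,d\mu\lesssim|E|^{1/p}|F|^{1-1/p}\le\alpha^{1-2\zeta}|F|.\tag{7}$$

**5.2 (Definition of $\mathscr G_0$).** Put $\theta_0(x)=2$, and $\theta_k(x)=\min\{\theta:P_x(\theta)\ge2^{-k}\}$ for $k\ge1$. Since $u$ is continuous, $\theta_k(x)\to0$.

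A dyadic $\theta<\theta_k(x)$ is a *$k$-event* of $(x,t)$ if the shell $\{\theta/16\le|\Delta_x|\le\theta\}$ has density at least $2^{-k-1}$ in some dyadic subcube of $I(x)$ containing $t$. These shells overlap boundedly, and their union has density at most $2^{-k}$ in $I(x)$. By the weak $(1,1)$ inequality, the number of $k$-events has mean at most $C$ over $I(x)$.

For $k\ge1$ put $S_k(x)=\{x':4|u(x)-u(x')|<\min(\theta_k(x),\theta_k(x'))\}$. By symmetry and 3.1,
$$\int\rho_{S_k(x)}(t,\ell_x(t))\,d\mu\lesssim2^{-k(1-\gamma/3)}|F| .$$

Let $B$ be a large integer, independent of $\alpha$. Let $\mathscr G_0$ be the set of $(x,t)$, with $x\in F$ and $t\in I(x)$, such that:

- (G1) for each $k\ge0$ there are at most $B(k+1)^2$ $k$-events;
- (G2) $\rho_{S_k(x)}(t,\ell_x(t))\le B2^{-k(1-2\gamma/3)}$ for each $k\ge1$;
- (G3) $\mathsf M\mathbf 1_{X(\ell_x,I(x)^*)}(t)\le B\alpha^6$;
- (G4) $\mathsf M\big(\mathbf 1_{I(x)}g(\cdot,\ell_x)\big)(t)\le B\alpha^{1-2\zeta}$.

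The complement of $\mathscr G_0$ has $\mu$ measure $\lesssim|F|/B$.

**5.3 (Stopping distances).** Fix $t$, and write $\pi x=(\ell_x(t),u(x))\in\mathbb R\times\mathbb R^m$. For $(x,t)\in\mathscr G_0$ form a nonincreasing sequence $(b_i(x))_{i\ge0}$ out of blocks $k=0,1,\dots$. Block $k$ has exactly $B(k+1)^2+1$ terms: first $\theta_k(x)$, then the $k$-events exceeding $\theta_{k+1}(x)$, then repetitions of $\theta_{k+1}(x)$. Put
$$D_i(q)=\inf\{b_i(x)+|q-\pi x|:(x,t)\in\mathscr G_0\}.$$
These functions are $1$-Lipschitz and nonincreasing in $i$. We write $\vartheta_k=D_i$ when $i$ is the first index of block $k$.

For each $i$ choose *Whitney balls* $\mathscr B=\mathbf B(q,R)$, with $R=D_i(q)/30$, which overlap boundedly and whose halves cover $\{D_i>0\}$. For $i=-1$ we use the single set $\mathscr B=\mathbb R\times\mathbf B(0,1)$, which is its own half, with $R=\infty$.

**5.4.** *For each Whitney ball $\mathscr B$ of $D_i$ there is a $C$-Lipschitz map $A:\mathbb R\to\mathbb R^m$ such that $|v-A(y)|\le CD_{i+1}(y,v)$ for all $(y,v)\in\mathscr B$.*

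*Proof.* For $i=-1$ take $A=0$. Otherwise let $i$ belong to block $k$. We claim that any $q=(y,v)$ and $q'=(y',v')$ in $\mathscr B$ satisfy
$$b:=|v-v'|\le100\big(|y-y'|+D_{i+1}(q)+D_{i+1}(q')\big).$$
If not, there are $x,x'$ as in the definition of $D_{i+1}$ such that
$$|y-y'|+b_{i+1}(x)+|q-\pi x|+b_{i+1}(x')+|q'-\pi x'|<b/100 .$$
Say $I(x')\subset I(x)$. Since $D_i(q)\ge14|q-q'|$, we have $b_i(x)>8b$. Since $\theta_{k+1}(x')<b/100$, (1) shows that $\{b/2\le|\Delta_x|\le2b\}$ has density at least $2^{-k-1}$ in $I(x')\ni t$. So the dyadic number in $[2b,4b)$ is a $k$-event of $(x,t)$ lying strictly between $b_{i+1}(x)$ and $b_i(x)$. This is impossible, and the claim holds.

Now define $A$ coordinatewise by $A(y)=\inf_{q'\in\mathscr B}\big(v'+100|y-y'|+100D_{i+1}(q')\big)$. $\square$

**5.5.** *There is $\mathscr G\subset\mathscr G_0$, with $\mu(\mathscr G_0\setminus\mathscr G)\lesssim|F|/B$, which has the following property. Let $(x,t)\in\mathscr G$ and $0<R\le\infty$, and let $k$ be least such that $\vartheta_k(\pi x)\le100R$. Then, for all $h>0$,*
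$$\mu_t\{x':|\pi x'-\pi x|\le R,\ |\ell_{x'}(t)-\ell_x(t)|\le h\}\lesssim B^22^{-k(1-\gamma)}h.\tag{8}$$

*Proof.* Remove the pairs with $\mathsf M_y\rho(t,\ell_x(t))>B^2$. By 3.2 they have measure $\lesssim|F|/B^2$. This settles the cases $k\le1$.

Let $\mathscr B$ be a Whitney ball of $\vartheta_k$, $k\ge1$, and let $S=\{x:(x,t)\in\mathscr G_0,\ \pi x\in\mathscr B\}$. Since $\theta_k(x)\ge\vartheta_k(\pi x)$ on $S$, we have $S\subset S_k(x)$ for each $x\in S$. So (G2) bounds $\rho_S(t,\cdot)$ everywhere. By the weak $(1,1)$ inequality,
$$\mu_t\big\{x\in S:\mathsf M_y\rho_{\pi^{-1}\mathscr B}(t,\ell_x(t))>B^22^{-k(1-\gamma)}\big\}\lesssim B^{-1}2^{-k\gamma/3}\mu_t(\pi^{-1}\mathscr B).$$
Remove these sets for all $k$ and $\mathscr B$. If $\vartheta_{k-1}(\pi x)>100R$, then $\mathbf B(\pi x,R)$ lies in a Whitney ball of $\vartheta_{k-1}$, and (8) follows. $\square$

Write $\mathscr G_x=\{t:(x,t)\in\mathscr G\}$. Let $c_0=c_0(m)$ be small, and let $F_1$ be the set of $x$ with $|I(x)\setminus\mathscr G_x|\le c_0|I(x)|$. We fix $B$ so that $|F_1|\ge|F|/2$. From now on implicit constants may depend on $B$.

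**5.6 (Definition of $\Theta$ and $e$).** Still for fixed $t$, put
$$\Theta(q,\theta)=\sup_k2^{-k/2}\min\{1,\theta/\vartheta_k(q)\}.$$
This is nondecreasing in $\theta$, and $\Theta(q',K\theta)\le2K\Theta(q,\theta)$ if $K\ge1$ and $|q-q'|\le K\theta$. Let $\mathscr A(q)$ be the set of dyadic $\theta'$ such that $(\theta'/2,\theta']$ contains some $D_i(q)$. Put
$$e(q,\theta)=\sum_{\theta'\in\mathscr A(q)}\Theta(q,\theta')^\zeta\min\{\theta/\theta',\theta'/\theta\}^{1/2}.$$
If $\Theta(q,\theta')>2^{-N}$, then $\theta'>2^{-N}\vartheta_{2N}(q)$. Only $\lesssim N^3$ elements of $\mathscr A(q)$ are that large. Hence
$$\sum_{\theta\text{ dyadic}}e(q,\theta)\lesssim1.\tag{9}$$

## 6. Summation over frequencies

**6.1 (Definitions).** Let $\mathscr D'$ be the standard dyadic grid translated by a uniform random vector of $[0,1]^m$. For $J\in\mathscr D'$, let $h_J$ be any of its $2^m-1$ Haar functions with values $\pm1$. Sums over $J$ include the sum over these. Put
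$$\Phi_J(\ell)=\langle h_Jf(\cdot,\ell)\rangle_J,\qquad\Phi_{J,\delta}(\ell)=\langle h_Jf_\delta(\cdot,\ell)\rangle_J,\qquad H_{J,\delta}(\ell)=\|\langle h_J\mathbf f_\ell\rangle_J\|,$$
$$V_{J,\delta}(\ell)=\sum_{J'\subset J\text{ dyadic}}\frac{l(J')}{l(J)}\,\frac{|J'|}{|J|}\,\|\langle\mathbf f_\ell\rangle_{J'}\| .$$
An argument $x$ stands for $\ell_x$. Suppose $\ell',\ell''$ are within $K\delta$ of $\ell$ on $J$, with $K\ge1$. Then (3), for the dyadic filtration, gives
$$\begin{gathered}V(\ell')\lesssim K^3V(\ell),\qquad|\Phi_{J,\delta}(\ell')-\Phi_{J,\delta}(\ell'')|\lesssim K^3\delta^{-1}\sup_J|\ell'-\ell''|\;V(\ell),\\ |\Phi_{J,\delta}(\ell')|\lesssim K^2\big(H(\ell)+\delta^{-1}l(J)|\nabla\ell'-\nabla\ell|\,V(\ell)\big).\end{gathered}\tag{10}$$

Let $\mu_J$ be the measure $|I(x)|^{-1}dx$ on $\{x\in F:J\subset I(x)\}$. Put
$$\mathscr Y_{J,\delta}(x)=\frac1\delta\int\Big(1+\frac{\sup_J|\ell_x-\ell_{x'}|}{\delta}\Big)^{-20}d\mu_J(x').$$
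This increases as $J$ shrinks. Finally, for $t\in J$ put
$$\mathscr Z_{J,\delta}(x,t)=H_{J,\delta}(x)^2+\big(e(\pi x,\delta/l(J))+l(J)\big)V_{J,\delta}(x)^2 .$$

**6.2.** *Let $\nu$ be a finite measure and $y(x)$ a real function. For the dyadic intervals $Y$ of finitely many consecutive generations, let sets $S_Y\subset\{x:y(x)\in Y\}$ be given, with $S_{Y'}\subset S_Y$ when $Y'\subset Y$. Assume $\nu_Y:=\nu(S_Y)/|Y|\lesssim1$. Let $\beta_Y$ be as in 2.6(b). Let $g_Y$ vanish off $S_Y$ and satisfy $|g_Y-c_Yh_Y(y(\cdot))|\le\beta_Yb_Y$ on $S_Y$, where $|c_Y|\le b_Y$. Then*
$$\int\Big|\sum g_Y\Big|^2d\nu\lesssim\sum b_Y^2\,\nu_Y^{1-\zeta}|Y| .$$

*Proof.* Let $\epsilon_Y$ be the $\nu$ mean of $h_Y$ on $S_Y$. The functions $c_Y(h_Y-\epsilon_Y)\mathbf 1_{S_Y}$ are orthogonal, so their sum obeys the bound. The rest is at most $\sum(|\epsilon_Y|+\beta_Y)b_Y\mathbf 1_{S_Y}$. By duality, Cauchy–Schwarz and Carleson's embedding theorem for the nested sets $S_Y$, it suffices to prove
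$$\sum_{Y\subset Y_0}(\epsilon_Y^2+\beta_Y^2)\,\nu_Y^{1+\zeta}|Y|\lesssim\nu(S_{Y_0}).$$

The terms with $\beta_Y$ sum to $\lesssim\int\sup_{Y\subset Y_0}(\nu_Y\mathbf 1_Y)^{1+\zeta}$. This is $\lesssim\nu(S_{Y_0})$ by the weak $(1,1)$ inequality and $\nu_Y\lesssim1$.

For the other terms, the densities of $\nu|_{S_Y}$ on the halves $Y_\pm$ are $(1\pm\epsilon_Y)\nu_Y$. Strict convexity gives
$$c\zeta\,\epsilon_Y^2\nu_Y^{1+\zeta}|Y|\le\sum_\pm\big((1\pm\epsilon_Y)\nu_Y\big)^{1+\zeta}|Y_\pm|-\nu_Y^{1+\zeta}|Y| .$$
Replacing $(1\pm\epsilon_Y)\nu_Y$ by $\nu_{Y_\pm}$ costs $\lesssim\nu\big(S_Y\setminus(S_{Y_+}\cup S_{Y_-})\big)$. These sets are disjoint, and what remains telescopes. $\square$

**6.3. Proposition.** *Let $t\in J\in\mathscr D'$, and let $\nu$ be the restriction of $\mu_J$ to a set of points $x$ with $(x,t)\in\mathscr G$. Then*
$$\int|\Phi_J|^2d\nu\lesssim\alpha^{-4\zeta}\sum_\delta\int\mathscr Y_{J,\delta}^{-3\zeta}\,\mathscr Z_{J,\delta}(\cdot,t)\,d(\nu+\alpha^4\mu_J).$$

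*Proof.* We drop the index $J$, and write $l=l(J)$ and $\theta=\delta/l$. A point $(y,v)$ is identified with the affine function of slope $v$ and value $y$ at $t$. Since $\rho$ is bounded, $\Phi=\sum\Phi_\delta$ in $L^2(\nu)$. So we may work with finitely many consecutive $\delta$.

Apply (8) with $R=CK\theta$ and $h=K\delta$, for dyadic $K\ge1$. For $(x,t)\in\mathscr G$ this gives
$$\mathscr Y_\delta(x)\lesssim\Theta(\pi x,\theta).\tag{11}$$
Together with 5.6 this implies the following. If $|q-\pi x|\lesssim K\theta$ and $D_i(q)\lesssim K\theta$, then
$$D_i(q)/\theta\lesssim K^2\,\mathscr Y_\delta(x)^{-\zeta}e(q,\theta).\tag{12}$$

*Step 1: blocks of frequencies.* For each $i\ge-1$ with $D_i(\pi x)>0$, assign to $x$ a Whitney ball $\mathscr B$ of $D_i$, of radius $R$, whose half contains $\pi x$. The corresponding *block* of $x$ consists of the $\delta$ with $D_{i+1}(\pi x)\le\theta\le R$. Let $\Theta_{\mathscr B}$ be the value of $\Theta$ at the centre and radius of $\mathscr B$, with $\Theta_{\mathscr B}=1$ if $i=-1$.

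The blocks are disjoint. Since $D_i(\pi x)\to0$, each $\theta$ outside the blocks is comparable to an element of $\mathscr A(\pi x)$. So is the largest dyadic $\theta$ of each nonempty block with $i\ge0$. By (9) and Cauchy–Schwarz,
$$|\Phi(x)|^2\lesssim\sum_{\delta\text{ in no block}}\Theta(\pi x,\theta)^{-\zeta}|\Phi_\delta(x)|^2+\sum_i\Theta_{\mathscr B}^{-\zeta}\Big|\sum_{\delta\in\text{block}}\Phi_\delta(x)\Big|^2.$$
By (11), each weight is $\lesssim\mathscr Y_\delta(x)^{-\zeta}$ for the $\delta$ concerned. So the first sum is acceptable, by (10).

Fix $i$ and $\mathscr B$. Let $A$ be given by 5.4, and put $\Gamma_\delta(y)=\Phi_\delta(y,A(y))$. In the block, (10) gives
$$|\Phi_\delta(x)-\Gamma_\delta(\ell_x(t))|\lesssim\theta^{-1}D_{i+1}(\pi x)\,V_\delta(x).$$
The factors $D_{i+1}(\pi x)/\theta$ have bounded sum over the block. So these differences are acceptable, by Cauchy–Schwarz and (12). It remains to estimate the sums of the $\Gamma_\delta$.

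*Step 2: one graph.* Take a randomly translated dyadic grid in $y$. The projection on the Haar functions of the intervals of length $\delta$ has as its expectation the convolution with a kernel $\psi_\delta$. Its symbol, $\sin^4(\delta\xi/4)/(\delta\xi/4)^2$, is positive on $\frac18\le|\delta\xi|\le2$. Choose a Schwartz kernel $\chi_\delta$, at scale $\delta$, which inverts it there.

For $|Y|=\delta\le lR$, let $S_Y$ be the set of $x$ assigned to $\mathscr B$ such that $\ell_x(t)\in Y$ and $\delta$ is in the block of $x$. These sets are nested, and $\nu_Y\lesssim1$ by (8). If $S_Y\ne\emptyset$, pick $x_Y\in S_Y$, let $y_Y=\ell_{x_Y}(t)$, and put
$$b_Y=\sup_y\big(1+|y-y_Y|/\delta\big)^{-3}|\Gamma_\delta(y)|+l\,V_\delta(y_Y,A(y_Y)).$$

Let $A_Y$ be as in 2.6(b). Since $l$ is small, $y\mapsto\Phi_\delta(y,A_Y(y))$ has spectrum in $\frac18\le|\delta\xi|\le2$, so it is reproduced by $\psi_\delta*\chi_\delta$. By (10) it differs from $\Gamma_\delta$ by $\lesssim(1+|y-y_Y|/\delta)^5\beta_Yb_Y$. Hence
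$$|\Gamma_\delta-\psi_\delta*\chi_\delta*\Gamma_\delta|\lesssim\beta_Yb_Y\quad\text{on }Y .$$
Let $c_Y=\langle h_Y\,(\chi_\delta*\Gamma_\delta)\rangle_Y$, so that $|c_Y|\lesssim b_Y$. On $S_Y$ define $g_Y$ as the value at $\ell_x(t)$ of $c_Yh_Y+\Gamma_\delta-\psi_\delta*\chi_\delta*\Gamma_\delta$. The sum of the $\Gamma_\delta$ over the block is then the expectation of $\sum g_Y$. We bound the latter for each grid.

Write $\mathscr Y_Y=\mathscr Y_\delta(x_Y)$ and $K_Y(x)=1+\delta^{-1}\sup_J|\ell_x-\ell_{x_Y}|$. Note that $K_Y\lesssim1$ on $S_Y$. There are two kinds of intervals $Y$.

- At least half of the integral defining $\mathscr Y_Y$ comes from $\pi^{-1}\mathscr B$. For these $Y$ use 6.2 and the inequality $\nu_Y^{1-\zeta}\le(\alpha^4\mathscr Y_Y)^{-\zeta}(\nu_Y+\alpha^4\mathscr Y_Y)$.
- Otherwise half of it comes from points with $K_Y\gtrsim R/\theta$, and (8) gives $\mathscr Y_Y\lesssim\theta/R$. For these $Y$ use Cauchy–Schwarz with the summable weights $(\theta/R)^\zeta$.

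Altogether,
$$\Theta_{\mathscr B}^{-\zeta}\int\Big|\sum g_Y\Big|^2d\nu\lesssim\alpha^{-4\zeta}\sum_Yb_Y^2\,\mathscr Y_Y^{-2\zeta}\int_{\pi^{-1}\mathscr B}K_Y^{-20}\,d(\nu+\alpha^4\mu_J).$$

*Step 3: summation.* Let $\pi x\in\mathscr B$ and $K=K_Y(x)$. Then $|\pi x-\pi x_Y|\lesssim K\theta$, so $D_{i+1}(\pi x)\lesssim K\theta$. By (10) and 5.4,
$$b_Y\lesssim K^3\big(H_\delta(x)+(D_{i+1}(\pi x)/\theta+l)V_\delta(x)\big).$$
Using (12) and $\mathscr Y_\delta(x)\le K^{20}\mathscr Y_Y$, we get
$$b_Y^2\,\mathscr Y_Y^{-2\zeta}\lesssim K^{10}\,\mathscr Y_\delta(x)^{-3\zeta}\mathscr Z_\delta(x,t).$$

Finally fix $x$ and $\delta$, and count the triples $(i,\mathscr B,Y)$ with $\pi x\in\mathscr B$, $|Y|=\delta$ and $K_Y(x)\le K$. For such a triple with $i\ge0$,
$$D_i(\pi x)\ge\theta,\qquad D_{i+1}(\pi x)\lesssim K\theta,\qquad D_{i+1}(\pi x)\le3R\le D_i(\pi x)/2 .$$
So there are $\lesssim1+\log K$ indices $i$, and $\lesssim K^2$ triples. The factor $K^{-20}$ makes the sum over dyadic $K$ converge. $\square$

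**6.4 (Stopping families).** Let $\mathscr J\subset\mathscr D'$ consist of subcubes of some disjoint top cubes in $I(x)$. Assume it contains every dyadic cube between a member and its top. Let $\partial\mathscr J$ be the set of children of members which are not members. Let $Z$ be the set of points lying in infinitely many members. Then
$$\sum_{J\in\mathscr J}\int_J\mathscr Z_{J,\delta}(x,t)\,dt\lesssim\sum_{J\in\partial\mathscr J}|J|V_{J,\delta}(x)^2+\int_Zf_\delta^*(t,\ell_x(t))^2dt.\tag{13}$$
For the terms $H^2$ this is the orthogonality of martingale differences. By (9), the other terms are $\lesssim\int\sup_{t\in J\in\mathscr J}V_{J,\delta}^2\,dt$. Now $V_{J,\delta}$ is a dyadic submartingale bounded by $2\langle\|\mathbf f_{\ell_x}\|\rangle_J$, so Doob's inequality applies.

**6.5. Proposition.** *There is $c_1=c_1(m)>0$ such that, for $0<\varepsilon\le\infty$,*
$$\sum_\delta\sum_J\int_J\int_{\{\mathscr Y_{J,\delta}\le\varepsilon\}}\mathscr Z_{J,\delta}\,d\mu_J\,dt\lesssim\min\{1,\varepsilon^{c_1}\}|F| .$$

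*Proof.* By 3.2 and 5.1, $\int w^2(1+\mathsf M_y\rho)\lesssim|F|$. Fix $\delta$. Apply (13) to the family $\mathscr J(x)$ of cubes $J\subset I(x)$ with $\mathscr Y_{J,\delta}(x)\le\varepsilon$ and with side above an arbitrary threshold. Give the set of pairs $(x,J)$, $J\in\partial\mathscr J(x)$, the measure $d\lambda=|J|\,|I(x)|^{-1}dx$. It suffices to show
$$\int V^2d\lambda\lesssim\min\{1,\varepsilon^{c_1}\}\int f_\delta^{*2}(1+\mathsf M_y\rho).\tag{14}$$
The bound with constant $1$ is Jensen's inequality. So let $\varepsilon<1$.

Let $\varphi$ be supported in the unit cube, with $\|\varphi\|_{C^{20}}\le1$, and let $\varphi_J$ be its transplant to $J$. Let $\phi_\delta$ be a Schwartz kernel with annular spectrum which reproduces $f_\delta$. Put
$$k_{x,J}(t,y)=|J|^{-1}\varphi_J(t)\phi_\delta(\ell_x(t)-y),\qquad Tg(x,J)=\int g\,k_{x,J}.$$
For $J\subset J'$ we have
$$\Big|\int k_{x,J}k_{x',J'}\Big|\lesssim\frac1{\delta|J'|}\Big(1+\frac{\sup_J|\ell_x-\ell_{x'}|}\delta\Big)^{-20}.$$
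Indeed, if $l(J)|u(x)-u(x')|$ is comparable to the supremum, integrate by parts in $t$, using that all primitives of $\phi_\delta$ are Schwartz. Otherwise $|\ell_x-\ell_{x'}|$ is comparable to its supremum throughout $J$.

For pairs with $J\subset J'$, the parent $\hat J$ of $J$ lies in $I(x')$. So the $\lambda$ integral of this bound over $(x',J')$ is $\lesssim\mathscr Y_{\hat J,\delta}(x)\le\varepsilon$. Consequently $\|\int_S\pm k\,d\lambda\|_2^2\lesssim\varepsilon\lambda(S)$ for every set $S$ of pairs and all signs. That is,
$$\lambda\{|Tg|>r\}\lesssim\varepsilon r^{-2}\|g\|_2^2 .$$
Also $\|Tg\|_\infty\lesssim\|g\|_\infty$ and $\int|Tg|d\lambda\lesssim\int|g|\mathsf M_y\rho$. Split $g$ at the heights $cr$ and $r/\varepsilon$, and integrate in $r$:
$$\int|Tg|^2d\lambda\lesssim\varepsilon\log(2/\varepsilon)\int g^2(1+\mathsf M_y\rho).$$
Apply this to the vertical translates of $f_\delta$. We obtain (14) with $\|\langle\varphi_J\mathbf f_{\ell_x}\rangle_J\|$ in place of $V$, and with constant $\varepsilon^{1/2}$.

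Finally, in the definition of $V$, truncate at side $l(J)/N$ and smooth the indicator functions of the remaining cubes. This gives
$$V\lesssim N^{-1}\langle\|\mathbf f_{\ell_x}\|^2\rangle_J^{1/2}+N^C\sum_\varphi\|\langle\varphi_J\mathbf f_{\ell_x}\rangle_J\| ,$$
with at most $N^C$ functions $\varphi$. Take $N$ to be a small power of $1/\varepsilon$. $\square$

## 7. Upper bound on the stopping cubes

**7.1 (Definition of the stopping cubes).** Let $x\in F_1$. Let $Z_x$ be the closed set of those $t$ such that $I(x)\setminus\mathscr G_x$ has density at most $7^{-m}/2$ in every open cube containing $t$. It does not depend on $\mathscr D'$.

The *top cubes* are the cubes of $\mathscr D'$ of side $2^{-13}l(I(x))$ which meet $Q(x)$. If $c_0$ is small, $Z_x$ fills at least half of each. Let $\mathscr J_x$ be the family of their dyadic subcubes $J$ such that $3J$ meets $Z_x$. At least half of each $J\in\mathscr J_x$ lies in $\mathscr G_x$.

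The *stopping cubes* are those in $\partial\mathscr J_x$. For a stopping cube $J$:

- $100J\subset I(x)$, and at least half of $7J$ lies in $\mathscr G_x$;
- $\operatorname{dist}(t,Z_x)\approx l(J)$ for $t\in2J$, so the cubes $2J$ overlap boundedly.

Given $\delta$, let $j(J)$ be the least integer such that $\delta L^{-j(J)}\le\alpha^{3\gamma}l(J)$.

**7.2.** *For each $\delta$, each $x\in F_1$ and each stopping cube $J$ of $x$ there is a set $X\subset2J$, with $|X|\lesssim\alpha^6|J|$, such that the following holds. Call $(x,t)$ **resonant** if, for some stopping cube $J$ of $x$, one has $t\in2J\setminus X$ and $\ell_x$ is coherent at $t$ from level $j(J)$. Then, for every $t$, every realization of $(U_k)$ and every interval $Y$ of length $\delta$,*
$$\mu_t\{x:(x,t)\text{ is resonant},\ \ell_x(t)\in Y\}\lesssim\alpha^{-C\gamma}\delta .$$

*Proof.* Put $R_i=L^{2i+4}\alpha^{-4\gamma}\delta/l(J)$. Let $\kappa_i$ be the least $k\le k_0$ such that $\vartheta_k(\pi x)\le100R_i$ at every time $t'\in7J\cap\mathscr G_x$. Put $\kappa_i=k_0$ if there is none. The $\kappa_i$ are nonincreasing, so we can fix $0\le i\le1/\gamma$ with $\kappa_i-\kappa_{i+1}\le\gamma k_0$. Write $k=\kappa_i$.

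If $k=k_0$, put $X=\emptyset$. Otherwise, for each $t'\in7J\cap\mathscr G_x$ there is $x'$ with $(x',t')\in\mathscr G_0$ and $\theta_k(x')+|\pi x'-\pi x|\le101R_i$ at time $t'$. We define a pair $(\ell,I)$ as follows.

- If one such $x'$ has $l(I(x'))\ge l(J)$, put $(\ell,I)=(\ell_{x'},I(x')^*)$.
- Otherwise put $(\ell,I)=(\ell_x,J^*)$. In this case the maximal cubes among the $I(x')$ are disjoint, lie in $9J$, and cover half of $7J$. By (1), the set $\{|\Delta_x|\le300R_i\}$ has density at least $2^{-k}$ in each of them.

In both cases $2J\subset I$ and $P(\ell,I,300R_i)\ge c2^{-k}$. Put $X=2J\cap X(\ell,I)$. Its measure is $\lesssim\alpha^6|J|$, by (G3) in the first case and by 4.2 in the second.

Now fix $t$ and $Y$. Choose one cube $J$ for each resonant $x$ with $\ell_x(t)\in Y$. At the cost of a factor $\lesssim k_0$ we may fix $i$ and $k$. By monotone convergence we may assume the sides $l(J)$ bounded below.

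Select points $x$ greedily, in order of increasing $l(J)$. Each time, discard all $x''$ with $|u(x'')-u(x)|\le R_{i+1}/2$, where $R_{i+1}$ is the radius belonging to the selected point. The selected slopes satisfy the hypotheses of 4.6. If $k<k_0$, then $(\ell,I,300R_i)$ is a $c2^{-k}$-certificate at any point of $\{t\}\times Y$. In either case 4.6 shows that $\lesssim\alpha^{-C\gamma}2^k$ points are selected.

Let $x$ be selected, with cube $J$. The points $x''$ discarded with it have stopping cubes at least as large as $J$, so $7J\subset I(x'')$. At every time $t'\in7J$ they satisfy
$$|\pi x''-\pi x|\le R_{i+1},\qquad|\ell_{x''}(t')-\ell_x(t')|\lesssim\alpha^{-4\gamma}\delta .$$
By the minimality of $\kappa_{i+1}$, there is $t'\in7J\cap\mathscr G_x$ at which (8) applies with an index at least $\kappa_{i+1}$. So these points have measure
$$\lesssim2^{-\kappa_{i+1}(1-\gamma)}\alpha^{-4\gamma}\delta\lesssim\alpha^{-C\gamma}2^{-k}\delta$$
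for $\mu_{t'}$, and therefore for $\mu_t$. Multiply the two bounds. $\square$

**7.3. Proposition.** *There is a grid $\mathscr D'$ for which*
$$\Sigma:=\sum_\delta\int_{F_1}\sum_{J\in\partial\mathscr J_x}\frac{|J|}{|I(x)|}V_{J,\delta}(x)^2\,dx\lesssim\alpha^{2+\eta-4\zeta}|F| .$$

*Proof.* Functions on $\mathbb R^n$ are evaluated at $(t,\ell_x(t))$. Put $\omega_\delta=f_\delta^{*2}/w_\delta$. Then $\sum_{\delta'\ge\delta}\omega_{\delta'}\le2w_\delta$, so (7) gives
$$\sum_\delta\int\omega_\delta\,d\mu\lesssim\alpha^{1-2\zeta}|F|.\tag{15}$$
Let $J$ be a stopping cube. By (G4), $\langle w^b\rangle_{2J}\lesssim\alpha^{1-2\zeta}$ for $1\le b\le2$. So for $r\in\{1,s\}$ and $\chi\ge0$, Hölder's inequality gives
$$\langle\chi f_\delta^{*r}\rangle_{2J}^{2/r}\lesssim\alpha^{2/r-1-2\zeta}\langle\chi^{2/r}\omega_\delta\rangle_{2J}.\tag{16}$$

Let $T_J$ be the set of points within $\alpha^{3\gamma}l(J)$ of the boundary of a dyadic subcube of $J$ of side at least $\alpha^\gamma l(J)$. The function $\mathbf f_{\ell_x,j(J)}$ is the convolution of $\mathbf f_{\ell_x}$ with a probability measure supported in $\mathbf B(0,\alpha^{3\gamma}l(J))$. Therefore
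$$V_{J,\delta}(x)\lesssim\big\langle(\alpha^\gamma+\mathbf 1_{T_J})f_\delta^*\big\rangle_{2J}+\big\langle\|\mathbf f_{\ell_x,j(J)}\|^s\big\rangle_J^{1/s}.$$

Consider the first term. On $2J$ we have $l(J)\approx\operatorname{dist}(t,Z_x)$, and this distance does not depend on the grid. So, given $(x,t)$, the probability that $t$ lies in some $T_J$ is $\lesssim\alpha^{2\gamma}$. By (15) and (16) with $r=1$, the first term contributes $\lesssim\alpha^{2+2\gamma-4\zeta}|F|$ to the expectation of $\Sigma$.

By (6), the square of the second term is
$$\lesssim\mathbb E\big\langle(\alpha^{2\eta}+\mathbf 1_X+\mathbf 1_{\rm res})f_\delta^{*s}\big\rangle_{2J}^{2/s},$$
where $\mathbf 1_{\rm res}$ is the indicator of the resonant pairs. We treat the three parts for a fixed grid and fixed $(U_k)$.

By (15) and (16), the part with $\alpha^{2\eta}$ contributes
$$\lesssim\alpha^{(2+4\eta)/s-4\zeta}|F|\le\alpha^{2+\eta-4\zeta}|F| .$$

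By Hölder's inequality, the part with $\mathbf 1_X$ is $\lesssim\alpha^3\langle f_\delta^{*2}\rangle_{2J}$. By (7) it contributes $\lesssim\alpha^3|F|$.

By (16), the last part contributes $\lesssim\alpha^{1-2\eta-2\zeta}\sum_\delta\int\mathbf 1_{\rm res}\,\omega_\delta\,d\mu$. The terms with $w_\delta\le\alpha^2$ add at most $2\alpha^2|F|$ to this sum. The functions $\omega_\delta$ and $w_\delta$ vary by a bounded factor on vertical intervals of length $\delta$. So by 7.2 the other terms add
$$\lesssim\alpha^{-C\gamma}\int_{\{w\ge c\alpha^2\}}w\lesssim\alpha^{-C\gamma-2\gamma}\int w^{1+\gamma}\lesssim\alpha^{-C\gamma-2\gamma}|E|\le\alpha^{p_*-\zeta-C\gamma-2\gamma}|F| .$$
Since $p_*>1$, and $\gamma,\eta,\zeta$ are small compared with $p_*-1$, the last part is $\lesssim\alpha^{2+\eta}|F|$. $\square$

## 8. Proof of the theorem

**8.1.** *The setting 5.1 cannot occur when $\alpha$ is small.*

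*Proof.* Take the grid of 7.3, and let $x\in F_1$. By 5.1(3), $f(\cdot,\ell_x)$ has mean $\gtrsim\alpha$ on one of the top cubes. Almost every point of $Z_x\cap I(x)$ belongs to $\mathscr G_x$. So (G4) gives
$$f=0\quad\text{and}\quad w\lesssim\alpha^{p_*(1-2\zeta)}\qquad\text{at }(t,\ell_x(t)),\text{ for almost every }t\in Z_x\cap I(x).$$
Stop the dyadic martingale of $f(\cdot,\ell_x)$ on leaving $\mathscr J_x$. It starts from a value $\gtrsim\alpha$ and ends at $0$ on at least half of that top cube. Hence
$$\alpha^2|I(x)|\lesssim\sum_{J\in\mathscr J_x}|J|\,|\Phi_J(x)|^2\le2\sum_{J\in\mathscr J_x}|J\cap\mathscr G_x|\,|\Phi_J(x)|^2 .$$

Let $\nu_{J,t}$ be the restriction of $\mu_J$ to $\{x\in F_1:J\in\mathscr J_x,\ t\in\mathscr G_x\}$. Integrating over $F_1$ and applying 6.3,
$$\alpha^2|F|\lesssim\alpha^{-4\zeta}\sum_\delta\sum_J\int_J\int\mathscr Y_{J,\delta}^{-3\zeta}\,\mathscr Z_{J,\delta}\,d(\nu_{J,t}+\alpha^4\mu_J)\,dt .$$
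We may assume $3\zeta\le c_1/2$. Put $\varepsilon=\alpha^{8/c_1}$. Summing 6.5 over dyadic ranges of $\mathscr Y$ shows that the terms with $\alpha^4\mu_J$ total $\lesssim\alpha^4|F|$. So do the terms with $\nu_{J,t}$ and $\mathscr Y\le\varepsilon$. By (13) for $\mathscr J_x$ and by 7.3, the remaining terms total
$$\lesssim\varepsilon^{-3\zeta}\big(\Sigma+\alpha^{2p_*(1-2\zeta)}|F|\big)\lesssim\alpha^{2+\eta-C\zeta}|F| .$$
Thus $1\lesssim\alpha^{\eta-C\zeta}$. Since $\zeta\ll\eta$, this is false for small $\alpha$. $\square$

**8.2 (Proof of (A) and (B)).** Suppose $p_*>1$. Restrict $\mathcal M$ to radii at most $cr_0$, and let $E$ be bounded and Borel. For each point of $\{\mathcal M\mathbf 1_E>\alpha\}$ choose a ball $\mathbf B(\sigma,r)$ with mean above $\alpha$. Enclose the concentric cube of side $4r$ in a cube of one of the grids of 2.1. By 3.1, a fixed proportion of $\{\mathcal M\mathbf 1_E>\alpha\}$ is a system satisfying 5.1(2) and 5.1(3). By 8.1, condition 5.1(4) must fail for small $\alpha$, so
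$$|\{\mathcal M\mathbf 1_E>\alpha\}|\lesssim\alpha^{-(p_*-\zeta)}|E| .$$
For the other values of $\alpha$ this follows from 3.2. By interpolation with $L^\infty$, $\mathcal M$ is bounded on $L^p$ for all $p>p_*-\zeta$, uniformly in $u$. This contradicts the definition of $p_*$. Hence $p_*=1$.

Partition $\mathbf G(n,n-1)$ into finitely many Borel sets such that, on each of them and in suitable orthonormal coordinates, the hyperplanes are graphs with slope at most $1$. On the preimage of each set, the slope is a function of $x$ with Lipschitz constant at most $C\operatorname{Lip}\mathbf W_0$. Extend it to $\mathbb R^n$, retract it onto the unit ball, and rescale. We obtain a slope field as in 2.2, and on that preimage the maximal function in (A) is at most $C\mathcal Mf$. This proves (A).

Conclusion (B) holds for continuous functions. It follows in general from (A), by localization and density. $\square$

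**8.3 (Proof of (C)).** Let $\epsilon_j(t)$ be the $j$th binary digit of $t\in[0,1]$, and let $\theta_j=2^{-4^{j+1}}$. Choose smooth functions $0\le\chi_j\le1$, equal to $\epsilon_j$ outside a subset of $[0,1]$ of measure $2^{-j-2}$, with $|\chi_j^{(k)}|\le C_k4^{jk}$. The slope field $u(\sigma)=\sum\theta_j\chi_j(\sigma)$ is smooth. It equals $\sum\theta_j\epsilon_j(\sigma)$ on a set $S$ of measure at least $\frac34$.

Let $N$ be a large dyadic number, and let $\phi$ be the $1$-periodic Fejér kernel of degree $N$. Put $u_i(t)=\sum_{k<i}\theta_k\epsilon_k(t)$. On $[0,1]\times[-1,2]$ define
$$f(t,y)=\prod_{N^2<i\le2N^2,\ \epsilon_i(t)=1}\phi\big(\theta_i^{-2}(y-tu_i(t))\big).$$
By lacunarity in $y$, $\|f\|_1=3$.

Let $x=(\sigma,y)\in S\times[0,1]$, and let $N^2<j\le2N^2$ satisfy $\epsilon_j(\sigma)=0$. Let $J$ be the dyadic interval whose first $j-1$ digits are those of $\sigma$ and whose $j$th digit is $1$. Consider $f(t,\ell_x(t))$ on a dyadic subinterval of $J$ of generation $2N^2$.

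The argument of the $j$th factor is within $2\theta_j^2$ of $\theta_j^{-2}(y-\sigma u(\sigma))$. The argument of any other factor $i$ is affine in $t$, with slope of modulus between $\theta_i^{-1}/2$ and $\theta_i^{-2}$. So the product of the other factors is $1$ plus at most $(3N)^{N^2}$ exponentials, with coefficients at most $1$ and frequencies at least $1/\theta_{N^2}$. Its mean on the subinterval is therefore at least $\frac12$.

It follows that $\mathcal Mf(x)\ge cN$ as soon as the fractional part of $\theta_j^{-2}(y-\sigma u(\sigma))$ is less than $1/(8N)$. For different $j$ these events in $y$ are independent, because they involve disjoint blocks of binary digits. Outside a set of $\sigma$ of measure $o(1)$, there are at least $N^2/4$ indices $j$ with $\epsilon_j(\sigma)=0$. Hence, for large $N$,
$$\big|[0,1]^2\cap\{\mathcal Mf\ge cN\}\big|\ge\tfrac12 .$$

So $\mathcal M$ is not continuous in measure on $L^1$. By Banach's principle there is $0\le f\in L^1$ with $\mathcal Mf=\infty$ on a set of positive measure. The supremum over radii bounded away from zero is finite almost everywhere. So on that set the averages of $f$ are almost everywhere unbounded as $r\to0$. $\square$
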